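\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\won}{{\boldsymbol 1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[0-1 law for invariant events of RWRE]
{A zero-one law for all invariant events of random walks in random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{2020 Mathematics Subject Classification.} Primary 60K37, secondary 60F20.}
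\thanks{\textit{Key words:}\quad Ergodicity, Harmonic Function, Random Environment, Random Walk, Zero-One Law}
\maketitle

{\footnotesize {\sc Abstract}.
We show that for a random walk in an i.i.d.\ elliptic random environment on $\Z^d$, $d\ge1$, every event which is invariant under translations and under the time shift has probability 0 or 1. The same holds in stationary, uniformly elliptic environments with finite range of dependence. Equivalently, bounded stationary harmonic functions are constant. The zero-one law for directional transience is a special case. The proof uses neither regeneration times nor an invariant measure.
}\vspace*{5mm}

\section{Introduction}
An \emph{environment} on $\Z^d$, $d\ge1$, is a family $\om=(\om(x,\cdot))_{x\in\Z^d}$, where $\om(x,\cdot)$ is a probability vector indexed by the $2d$ nearest neighbors of $x$. We write $\Om$ for the set of environments and $\theta^x$ for the translation $(\theta^x\om)(y,y')=\om(x+y,x+y')$. A probability measure $\PP$ on $\Om$, with expectation $\EE$, is \emph{elliptic} if all entries of $\om$ are a.s.\ positive, and \emph{uniformly elliptic} if they are a.s.\ bounded below by a positive constant. Let $\mathcal W$ be the space of nearest-neighbor paths $X=(X_n)_{n\ge0}$. The \emph{quenched law} $P_{x,\om}$ on $\mathcal W$ is that of the Markov chain with starting point $x$ and transition matrix $\om$. The \emph{annealed law} on $\Om\times\mathcal W$ is $P_x:=\PP(d\om)P_{x,\om}(dX)$, with expectation $E_x$. This is the model of a \emph{random walk in a random environment} (RWRE).

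We call a measurable set $A\subseteq\Om\times\mathcal W$ \emph{invariant} if for all $\om$, $X$ and $x$,
\[
\won_A\big(\om,(X_n)_n\big)=\won_A\big(\om,(X_{n+1})_n\big)=\won_A\big(\theta^x\om,(X_n-x)_n\big).
\]
Such events describe the long-time behavior of the walk without reference to an origin of time or space. For an ordinary random walk they are trivial, by Kolmogorov's zero-one law for the increments. For RWRE the increments are neither independent nor stationary, and it is conceivable that walkers with different asymptotic behavior coexist in one environment.

The best known instance of this problem goes back to Kalikow \cite{Ka81} and concerns the events $A_\ell:=\{X_n\cdot\ell\to\infty\}$, $\ell\in\R^d\setminus\{0\}$. For i.i.d.\ elliptic environments, $P_0[A_\ell]\in\{0,1\}$ was proved for $d=2$ by Zerner and Merkl \cite{ZM01}, and again, more simply, by Zerner \cite{Ze07}. For $d\ge3$ it is proved in the recent preprint \cite{OA26a}, and \cite{OA26b} treats uniformly elliptic environments with finite range of dependence. Some independence is needed. There are ergodic counterexamples \cite{ZM01,Ze07}, and even uniformly elliptic and mixing ones \cite{BZZ06,He13}.

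These results are tied to the events $A_\ell$. The planar proofs force two paths which traverse a strip in opposite directions to cross. The proof in \cite{OA26a} cuts the paths into independent pieces at the regeneration times of \cite{SZ99}, which exist only for directionally transient walks. For general invariant events the classical tool is the environment viewed from the particle, $(\theta^{X_n}\om)_n$. If this Markov chain has an invariant probability measure equivalent to $\PP$, then that measure is ergodic, see \cite{Ko85}. However, such a measure is known to exist only in special cases, and there are i.i.d.\ elliptic environments which have none \cite{Sa13}.

The purpose of this paper is to prove the zero-one law for all invariant events at once. We use the norm $|x|:=\max_i|x_i|$. We say that $\PP$ has \emph{range of dependence} $\rho$ if the restrictions of $\om$ to any two sets at distance greater than $\rho$ are independent.

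\begin{theorem}\label{main}
Let $d\ge1$ and assume that
\begin{itemize}
\item[(I)] the vectors $\om(x,\cdot)$, $x\in\Z^d$, are i.i.d.\ and $\PP$ is elliptic, or
\item[(II)] $\PP$ is stationary, uniformly elliptic and has finite range of dependence.
\end{itemize}
Then $P_0[A]\in\{0,1\}$ for every invariant event $A$.
\end{theorem}

Theorem \ref{main} contains the zero-one laws of \cite{ZM01,Ze07,OA26a,OA26b}, and its proof does not use them. To our knowledge it is new in every dimension $d\ge2$, also for uniformly elliptic i.i.d.\ environments. It applies in particular to walks which are not transient in any direction, at arbitrary strength of the disorder. For example, their displacement exponents and their constants in any law of the iterated logarithm are deterministic.

Here is an outline of the proof. Suppose that there are two types of walkers, those in $A$ and those in $A^c$. Start a unit mass of walkers at every site, and let each walker guess its type from its first steps. Most guesses are right. Therefore, a typical walker never visits a site at which a noticeable share of the passing mass has made the opposite guess. Now run a walker $X$ to a large distance $R$. From its endpoint start a walker $Y$ of the other type in an independent environment. The mass which meets a path grows at most polynomially with the scale, so we can arrange that the mass meeting $Y$ is not much smaller than the mass meeting $X$. Then $Y$ has to get away from the path of $X$, because otherwise it would lead its own mass onto that path. If we cut $X$ at its first contact with $Y$ and let it continue along $Y$, we obtain a walker which does visit a forbidden site. The price for this surgery is only about the entropy of the endpoint of $X$. It follows that the first forbidden visit occurs at scale $R$ with probability at least $c/(\log R\,\log\log R)$. This is not summable along a geometric sequence of scales.

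Several ingredients are borrowed. Comparing two walkers by means of the martingale $P_{X_n,\om}[A]$ is the method of \cite{ZM01,Ze07}. Gluing an environment along a path into an independent one was used by Berger \cite{Be08}. The treatment of the random endpoint in Step 4 below, through the running maxima of its conditional probabilities, is taken from \cite{OA26a}. Lemma \ref{dom} is the classical domination principle, and Lemma \ref{max} is a relative of Hopf's maximal inequality. The new part is the comparison of masses, which replaces planarity and regeneration.

Section 2 contains the proof of Theorem \ref{main}. In Section 3 we derive some consequences.

\section{Proof of Theorem \ref{main}}
A \emph{box} is a set $B(x,r):=\{y\in\Z^d\mid |y-x|<r\}$ with $x\in\Z^d$, $r\in\N$. Let $H_S:=\inf\{t\ge0\mid X_t\in S\}$ and $T_D:=\inf\{t\ge 0\mid X_t\notin D\}$. By ellipticity, $T_D$ is a.s.\ finite for finite $D$. We write $X[s,t)$ for the set $\{X_i\mid s\le i<t\}$, and similarly $X[s,t]$.

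We treat (I) and (II) together. Let the integer $\rho$ be the range of dependence, with $\rho=0$ in case (I), and put $\overline S:=\{y\mid\dist(y,S)\le\rho\}$. In both cases $\PP$ is ergodic, and there is $\kappa\in(0,1]$ such that a.s.
\begin{equation}\label{kappa}
P_{x,\om}[H_{\{y\}}<T_D]\ge\kappa\quad\mbox{for all boxes $D$ and all $x,y\in D$ with $|x-y|\le\rho$.}
\end{equation}
In case (I) we have $\overline S=S$ and $\kappa=1$.

Assume that $A$ is invariant and that
\[
q:=P_0[A]\,P_0[A^c]>0.
\]
Set $A^+:=A$, $A^-:=A^c$ and $u^\si(x):=u^\si(x,\om):=P_{x,\om}[A^\si]$ for $\si\in\{+,-\}$. By invariance, $u^\si(x,\om)=u^\si(0,\theta^x\om)$ and $u^\si(X_t)=P_{0,\om}[A^\si\mid X_0,\ldots,X_t]$. Moreover, $u^\si$ is harmonic for $\om$, and
\begin{equation}\label{conv}
u^\si(X_t)\longrightarrow\won_{A^\si}\quad P_0\mbox{-a.s.}
\end{equation}

\begin{lemma}\label{finite}
$\PP$-a.s., for all $y\in\Z^d$, we have $0<u^+(y)<1$ and $\sum_xP_{x,\om}[H_{\{y\}}<\infty]<\infty$.
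\end{lemma}
\begin{proof}
If $u^+(\cdot,\om)$ were constant with positive probability, then by ergodicity it would a.s.\ equal $P_0[A]$, contrary to (\ref{conv}). So it is a.s.\ non-constant, and the first claim follows from the maximum principle.

Let $\Delta(y):=\sum_{y'}\om(y,y')(u^+(y')-u^+(y))^2$. By stationarity, and since $u^+(X_t)$ is a martingale with values in $[0,1]$,
\[
\EE\Big[\Delta(0)\sum_xP_{x,\om}[H_{\{0\}}<\infty]\Big]=\EE\Big[\sum_y\Delta(y)P_{0,\om}[H_{\{y\}}<\infty]\Big]\le E_0\Big[\sum_{t\ge0}\Delta(X_t)\Big]\le1.
\]
Hence the second claim holds at all $y$ with $\Delta(y)>0$. There is a.s.\ such a $y$. The claim extends to any other site $y'$ since $P_{x,\om}[H_{\{y\}}<\infty]\ge P_{x,\om}[H_{\{y'\}}<\infty]P_{y',\om}[H_{\{y\}}<\infty]$ and the last factor is positive.
\end{proof}

For a box $D$, a set $S$ and a real function $\nu$ on $D$ let
\[
h_D(x,S):=P_{x,\om}[H_S<T_D]\quad\mbox{and}\quad\nu h_D(S):=\sum_{x\in D}\nu(x)h_D(x,S).
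\]
\begin{lemma}\label{dom}
If $\nu h_D(\{y\})\le\nu' h_D(\{y\})$ for all $y\in S$, then $\nu h_D(S)\le\nu' h_D(S)$.
\end{lemma}
\begin{proof}
Decomposing according to the last visit to $S$ before $T_D$ gives $h_D(x,S)=\sum_{y\in S\cap D}h_D(x,\{y\})w(y)$ with weights $w(y)\ge0$ which do not depend on $x$.
\end{proof}

We now fix the constants. Let $\gamma:=q/100$, choose an integer $b\ge10d/\gamma$ and set
\[
K:=b^{200d/\gamma},\qquad\delta:=\frac{\kappa\gamma}{20K},\qquad\eps:=\frac{\kappa\gamma^2\delta}{100},\qquad r_j:=b^{3j},\qquad D_j:=B(0,r_j).
\]
For some $m\in\N$ there is a $\{+,-\}$-valued function $\chi$ of $X_0,\ldots,X_m$ and of the restriction of $\om$ to $V:=B(0,m+1)$ such that the symmetric difference of $A$ and $\{\chi=+\}$ has $P_0$-probability at most $\eps$. We call $\chi$ the \emph{guess} of the walker. The guess of a walker starting at $x$ is the same function of $(\theta^x\om,X-x)$. By the strong Markov property,
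\begin{equation}\label{guess}
P_0\left[\chi=\si,\ \exists t\ge m:\ u^{-\si}(X_t)\ge1/2\right]\le2\eps\qquad(\si=\pm).
\end{equation}

For a box $D$ and a set $S$ define
\begin{align*}
F_D(S,\om)&:=\sum_{x\in D}P_{x,\om}[H_S<T_D],\\
L^\si_D(S,\om)&:=\#\{x\in D\mid\dist(x,S)\le m\}+\sum_{x\in D:\,\dist(x,S)>m}P_{x,\om}[\chi=-\si,\ H_S<T_D].
\end{align*}
Thus $F_D$ is the mass of the walkers from $D$ which meet $S$, and $L^\si_D$ bounds the part of this mass with guess $-\si$. Both are increasing and subadditive in $S$, and $F_D$ is increasing in $D$. It is crucial that \emph{neither depends on the restriction of $\om$ to $S$}. Put
\[
V_t:=V\cup X[0,t)\quad\mbox{and}\quad S_j:=\overline{V_{T_{D_j}}}.
\]
Our first estimate says that nearly all the mass which meets a typical path shares the guess of that path.

\begin{lemma}\label{one}
For $\si=\pm$ and all large $j$,
\[
P_0\left[\chi=\si,\ L^\si_{D_j}(S_j,\om)+F_{D_j}(\overline V,\om)>\delta F_{D_{j+1}}(S_j,\om)\right]\le\gamma.
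\]
\end{lemma}
\begin{proof}
Let $N:=(2m+2\rho+1)^d$. By Lemma \ref{finite} we can choose $\eta\in(0,1/2)$ such that $U:=\{y\mid u^\si(y)>1-\eta\}$ satisfies $N\,\PP[0\in U]\le\eps$. For a box $Q$ define
\begin{align*}
\nu_Q(y)&:=N\won_U(y)+\kappa^{-1}\sum_{x\in Q}P_{x,\om}[\chi=-\si,\ m<T_Q,\ X_m=y]\qquad(y\in Q),\\
C_Q&:=\left\{y\in Q\cap U\ \big|\ \nu_Qh_Q(\{y\})>(\delta/2)F_Q(\{y\},\om)\right\}.
\end{align*}
Since $C_Q\subseteq U$, Lemma \ref{dom} and (\ref{guess}) give
\[
\frac\delta2\,\EE[F_Q(C_Q,\om)]\le\EE[\nu_Qh_Q(C_Q)]\le\Big(\eps+\frac{2\eps}\kappa\Big)\#Q.
\]
Now let $Q:=B(\xi,br_j)$, where $\xi$ is independent of $(\om,X)$ and uniform on $B(0,br_j)$. Then $Q\subseteq D_{j+1}$, and the origin is uniformly placed in $Q$. By stationarity, $X$ visits $C_Q$ before $T_Q$ with probability at most $6\eps/(\kappa\delta)\le\gamma/4$. Moreover, $D_j\not\subseteq Q$ has probability at most $d/b\le\gamma/10$.

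Suppose that neither of these two events occurs. Then $S:=X[0,T_{D_j})\cap U$ is contained in $(Q\cap U)\setminus C_Q$, and
\begin{equation}\label{late}
L^\si_{D_j}(\overline S,\om)\le\nu_Qh_Q(S)\le\frac\delta2F_Q(S,\om)\le\frac\delta2F_{D_{j+1}}(S_j,\om).
\end{equation}
The second inequality is Lemma \ref{dom}. For the first, note that at most $N\#S$ sites are within distance $m$ of $\overline S$. A walker from any other site can reach $\overline S$ only after time $m$. If it does so before $T_{D_j}$, then by (\ref{kappa}) it goes on to $S$ inside $D_j$ with probability at least $\kappa$.

Finally, $S_j\subseteq\overline S\cup\overline W$, where $W:=V\cup(X[0,\infty)\setminus U)$. On $A^\si$ the set $W$ is a.s.\ finite by (\ref{conv}). By Lemma \ref{finite}, $L^\si_{D_j}(\overline W,\om)+F_{D_j}(\overline V,\om)$ is then bounded in $j$, whereas $F_{D_{j+1}}(S_j,\om)\ge r_j\to\infty$. Together with (\ref{late}) this bounds the probability in the lemma by $\eps+\gamma/4+\gamma/10+o(1)$.
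\end{proof}

We also need an estimate of this kind which holds for all scales simultaneously. For this we divide the life of a walker into stages. Fix $j_0$ with $r_{j_0}\ge10(m+\rho+1)$. Equip each walker with a sequence $\xi=(\xi_j)_{j\ge j_0}$ of independent variables, independent of $(\om,X)$, where $\xi_j$ is uniform on $B(0,b^2r_j)$. We keep the notation $P_{x,\om}$ and $P_x$ for the enlarged spaces. Set $\tau_{j_0-1}:=m$ and, for $j\ge j_0$,
\[
Q_j:=B(X_{\tau_{j-1}}+\xi_j,\,b^2r_j),\qquad\tau_j:=\inf\{t\ge\tau_{j-1}\mid X_t\notin Q_j\}.
\]
\emph{Stage $j$} is the time interval $[\tau_{j-1},\tau_j)$. Note that $Q_j$ is uniform among the boxes of its size which contain $X_{\tau_{j-1}}$, and that
\begin{equation}\label{near}
|X_t-X_0|\le m+\sum_{j_0\le i<j}2b^2r_i\le r_j/8\quad\mbox{for all }t\le\tau_{j-1}.
\end{equation}
The mass with guess $\si$ which begins stage $j$ at $y$ is $\mu_j^\si(y):=\sum_xP_{x,\om}[\chi=\si,X_{\tau_{j-1}}=y]$. For a box $Q$ let
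\begin{align*}
\psi_j^\si(S,Q,\om)&:=\mu^\si_jh_Q(S),\qquad\psi_j:=\psi_j^++\psi_j^-,\\
M_j^\si(Q,\om)&:=\left\{y\in Q\ \big|\ \psi_j^{-\si}(\{y\},Q,\om)>\delta\,\psi_j(\{y\},Q,\om)\right\}.
\end{align*}
The sites of $M^\si_j$ are the ``forbidden'' sites for a walker with guess $\si$. Let $G_j^\si$ be the event that for no $i\in[j_0,j)$ does the walker visit $M_i^\si(Q_i,\om)$ during stage $i$. By (\ref{near}), for a walker starting at 0 this event is determined by $\xi$, the path up to time $\tau_{j-1}$, and the restriction of $\om$ to $D_j$.

\begin{lemma}\label{max}
$P_0[\{\chi=\si\}\setminus G_j^\si]\le4\eps/\delta\le\gamma^2/25$ for $\si=\pm$ and all $j\ge j_0$.
\end{lemma}
\begin{proof}
Let $U:=\{y\mid u^\si(y)\ge1/2\}$. Let $\mathcal N$ be the event that the walker visits $M_i^\si(Q_i,\om)\cap U$ during stage $i$ for some $i\in[j_0,j)$. We decompose $\mathcal N$ according to the last such visit. Under $P_{x,\om}$, the probability that $\chi=\si'$ and that this visit takes place in stage $i$, with $Q_i=Q$, at a given site $y\in M_i^\si(Q,\om)\cap U$ equals
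\[
\sum_{x'\in Q}P_{x,\om}[\chi=\si',X_{\tau_{i-1}}=x']\ h_Q(x',\{y\})\ w_i(y,Q,\om).
\]
Here $\#Q\cdot w_i(y,Q,\om)$ is the probability that a walker which is at $y$ in stage $i$ with box $Q$ makes its last such visit at $y$ in stage $i$. This weight is translation covariant and depends neither on $x$ nor on $\si'$. Take $x=0$, sum over $i,Q$ and $y$, and use stationarity to move $y$ to the origin. The sum over $y$ becomes a sum over starting points, and we get
\[
P_0[\chi=\si',\mathcal N]=\sum_{i}\sum_{Q\ni0}\EE\left[\won\{0\in M_i^\si(Q,\om)\cap U\}\ \psi_i^{\si'}(\{0\},Q,\om)\ w_i(0,Q,\om)\right]
\]
for $\si'=\pm$, where $Q$ runs through the boxes of the size of $Q_i$. By the definition of $M_i^\si$ and (\ref{guess}) it follows that
\[
\delta P_0[\mathcal N]\le P_0[\chi=-\si,\mathcal N]\le2\eps.
\]
If neither $G_j^\si$ nor $\mathcal N$ occurs, then the walker visits $U^c$ at some time $t\ge m$. The probability that this happens and $\chi=\si$ is at most $2\eps$, again by (\ref{guess}).
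\end{proof}

Next we introduce a second environment. Under a measure $\bP$, with expectation $\bE$, let $(\om,X,\xi)$ have law $P_0$ and let $\om'$ be independent with law $\PP$. Denote by $\F_t$ the $\si$-field generated by $\xi$, $X_0,\ldots,X_t$ and the restriction of $\om$ to $V_t$. This is a filtration, and $\chi$ is $\F_m$-measurable.

The quenched probability of the first $t$ steps involves only the sites of $V_t$. Hence, given $\F_t$, the law of $\om$ is $\PP$ conditioned on the observed values on $V_t$. In particular, outside $\overline{V_t}$ the environment has its original law. Define the \emph{glued environment} $\om^t$ to be $\om$ on $V_t$ and $\om'$ outside $\overline{V_t}$. In case (II), sample its values on $\overline{V_t}\setminus V_t$, with independent extra randomness, from their conditional distribution under $\PP$ given the values of $\om^t$ at all other sites. Then
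\begin{equation}\label{glue}
\mbox{the law of $\om^t$ given $(\om,X,\xi)$ is the law of $\om$ given $\F_t$.}
\end{equation}
Applying this on the events $\{T_{D_j}=t\}$ shows that for $j\ge j_0$,
\begin{equation}\label{swap}
\big(\chi,\,S_j,\,\om|_{S_j^c}\big)\quad\mbox{and}\quad\big(\chi,\,S_j,\,\om'|_{S_j^c}\big)\quad\mbox{have the same law.}
\end{equation}

Let $a_j:=F_{D_j}(S_j,\om)$ and $a_j':=F_{D_j}(S_j,\om')$. We call $j$ \emph{regular} if
\[
\bP[a_{j+2}>Ka_j]+\bP[a'_{j+2}>Ka'_j]\le\gamma.
\]
Both sequences are increasing, and $1\le a_j,a'_j\le\#D_j\le b^{4dj}$. Therefore $\sum_{j=1}^J\log(a_{j+2}/a_j)\le24dJ\log b$, so at most $\gamma J/8$ indices $j\le J$ satisfy $a_{j+2}>Ka_j$. The same holds for $(a'_j)$. Taking expectations, we see that at most $J/4$ indices $j\le J$ are not regular. Hence at least half of the integers in each interval $(2^i,2^{i+1}]$ are regular, and
\begin{equation}\label{div}
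\sum_{j\ge2\ \mathrm{regular}}\frac1{j\log j}=\infty.
\end{equation}

The events $G^\si_j$ decrease in $j$, so the numbers $\alpha_j^\si:=P_0[G_j^\si\setminus G_{j+1}^\si]$ satisfy $\sum_j(\alpha_j^++\alpha_j^-)\le2$. In view of (\ref{div}), the following proposition gives a contradiction and thus proves Theorem \ref{main}.

\begin{proposition}\label{key}
There is $c>0$ such that $\alpha_j^++\alpha_j^-\ge c/(j\log j)$ for all large regular $j$.
\end{proposition}
\begin{proof}
Fix a large regular $j$ and abbreviate
\[
r:=r_j,\qquad T:=T_{B(0,br)},\qquad z:=X_T,\qquad Q:=Q_j,\qquad D:=D_{j+1},\qquad S:=S_{j+1}.
\]
We drop $j$ and $Q$ from the notation for $\psi$ and $M$. Note that $S\supseteq\overline{X[0,T]}$ and that $\om^t=\om'$ outside $S$ for all $t\le T$.

Given all the variables introduced so far, let $Y$ be a walk started at $z$ in the environment $\om'$. Let $\zeta_0$ and $\zeta$ be its exit times from $B(z,r)$ and $B(z,2r)$. Since $z$ is independent of $\om'$, the pair $(\theta^z\om',Y-z)$ has law $P_0$. We denote the guess of $Y$ by $\hat\chi$ and the analogues of $S_j$ and $a_j$ by
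\[
\hat S:=(z+\overline V)\cup\overline{Y[0,\zeta_0)}\qquad\mbox{and}\qquad a:=F_{B(z,r)}(\hat S,\om')\ge1.
\]
The time at which we shall cut $X$ is
\[
s:=\min\{t\ge0\mid\dist(X_t,Y[0,\zeta])\le\rho\}.
\]
We have $s\le T$. Since $|X_s|\ge br-2r-\rho>r$, we also have $s>\tau_{j-1}$ by (\ref{near}). Moreover, $Y[0,\zeta]$ is at distance greater than $\rho$ from $V_s\cup D_j$. In particular, $\om^s=\om'$ on $Y[0,\zeta]$.

\medskip\noindent{\bf Step 1: A typical configuration.}
Let $\mathcal T^\si$ be the event that
\begin{align}
&\chi=\si,\quad\hat\chi=-\si,\quad a_j'\le a,\label{ta}\\
&Q\supseteq B(0,2br),\label{tb}\\
&F_D(S,\om')\le Ka,\quad L_D^\si(S,\om')\le\delta Ka,\label{tc}\\
&L^{-\si}_{B(z,r)}(\hat S,\om')+F_{B(z,r)}(z+\overline V,\om')\le\delta Ka,\label{td}\\
&Y_\zeta\notin M^{-\si}(\om').\label{te}
\end{align}
We claim that
\begin{equation}\label{typ}
\bP[\mathcal T^+]+\bP[\mathcal T^-]\ge q-9\gamma.
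\end{equation}
The pair $(\chi,a_j')$ is a function of $\om$, $X$ and $\om'|_{D_j}$. Given these, $\om'$ has its original law on $B(z,r)$, so $(\hat\chi,a)$ is distributed like $(\chi,a_j)$. By (\ref{swap}), the pairs $(\chi,a_j')$ and $(\hat\chi,a)$ are therefore i.i.d. By symmetry, (\ref{ta}) holds for some $\si$ with probability at least
\[
\tfrac12\bP[\chi\ne\hat\chi]=P_0[\chi=+]\,P_0[\chi=-]\ge q-\eps.
\]
By (\ref{near}), condition (\ref{tb}) holds if $|\xi_j|\le b^2r-3br$. So it fails with probability at most $3d/b\le\gamma$.

By Lemma \ref{one} for the index $j+1$ and (\ref{swap}), we have $L_D^{\chi}(S,\om')\le\delta a'_{j+2}$ except with probability $2\gamma$. Also, $F_D(S,\om')\le a'_{j+2}$. If in addition $a'_{j+2}\le Ka_j'$, then (\ref{ta}) implies (\ref{tc}). In the same way (\ref{td}) follows from Lemma \ref{one} applied to $Y$ and the bound $a_{j+2}\le Ka_j$ for $Y$. As $j$ is regular, (\ref{tc}) and (\ref{td}) together cost at most $5\gamma$.

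For (\ref{te}), equip $Y$ with its own stages and boxes $\hat Q_i$. Given the two paths, the environments and all boxes with index less than $j$, the centers of $Q$ and $\hat Q_j$ are uniform on two translates of $B(0,b^2r)$. By (\ref{near}) these differ by a shift of length at most $2br$. So we can couple the boxes in such a way that $\hat Q_j\ne Q$ has probability at most $2d/b\le\gamma$. If $\hat Q_j=Q$ and (\ref{tb}) holds, then $\zeta$ belongs to stage $j$ of $Y$. Lemma \ref{max}, applied to $Y$ with the index $j+1$, shows that (\ref{te}) costs at most a further $\gamma$. This proves (\ref{typ}).

\medskip\noindent{\bf Step 2: $Y$ leads to a forbidden site of the glued environment.}
We show that
\begin{equation}\label{lead}
\bP\left[\mathcal T^\si,\ Y_\zeta\notin M^\si(\om^s)\right]\le2\gamma.
\end{equation}
For $C\subseteq\Z^d$ let $g_C(y):=P_{y,\om'}[H_C\le T_{B(z,2r)}]$ and
\[
\Phi(C):=\sum_{x\in B(z,r)}P_{x,\om'}\left[\chi=-\si,\ \mbox{the walker visits $C$ during }[m,T_{B(z,2r)}]\right].
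\]
The set function $\Phi$ is subadditive. By the strong Markov property,
\begin{equation}\label{pass}
\Phi(C')\le\Phi(C)/\gamma\quad\mbox{if $C'\subseteq B(z,r)$ and $g_C\ge\gamma$ on $C'$.}
\end{equation}
Define successively
\begin{align*}
k&:=\zeta_0\wedge\inf\{t\ge0\mid g_S(Y_t)<\gamma\},\\
s_0&:=\min\{t\ge0\mid\dist(X_t,Y[0,k])\le\rho\},\\
E&:=\{y\in Q\mid|y-z|=2r\}\setminus\big(M^{-\si}(\om')\cup M^\si(\om^{s_0})\big),\\
k'&:=\zeta_0\wedge\inf\{t\ge k\mid g_E(Y_t)<\gamma\}.
\end{align*}
Given $X$, $\xi$ and all the environments, $k$ and $k'$ are stopping times for $Y$, and $E$ is known at time $k$. By (\ref{pass}),
\begin{equation}\label{split}
\Phi(Y[0,k'))\le\Phi(Y[0,k))+\Phi(Y[k,k'))\le\big(\Phi(S)+\Phi(E)\big)/\gamma.
\end{equation}

Assume now that $\mathcal T^\si$ occurs. Then $\Phi(S)\le L_D^\si(S,\om')\le\delta Ka$. Next we bound $\Phi(E)$. By (\ref{near}), a walker from $B(z,r)$ begins stage $j$ before it leaves $B(z,2r)$. Due to (\ref{tb}) this gives
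\[
\Phi(E)\le\psi^{-\si}(E,\om')=:\lambda.
\]
For any environment $\tilde\om$, the quantity $\psi^{\si'}(E,\tilde\om)$ is the total mass of the walkers with guess $\si'$ which begin stage $j$ in $Q$ and then hit $E$ before leaving $Q$. Until that moment they stay in $D$. Those which have not visited $S$ by then have the same weight in $\om'$ and in $\om^{s_0}$. If they start at distance greater than $m$ from $S$, they also have the same guess in both environments. Since $F_D(S,\om^{s_0})=F_D(S,\om')$, we obtain
\[
\lambda\le\psi^{-\si}(E,\om^{s_0})+L_D^\si(S,\om')\qquad\mbox{and}\qquad\psi(E,\om^{s_0})\le\psi(E,\om')+F_D(S,\om').
\]
On the other hand, the definition of $E$ and Lemma \ref{dom} yield
\[
\psi^{-\si}(E,\om^{s_0})\le\delta\,\psi(E,\om^{s_0})\qquad\mbox{and}\qquad\psi^\si(E,\om')\le\delta\,\psi(E,\om').
\]
The last inequality implies $\psi(E,\om')\le2\lambda$. Combining these bounds with (\ref{tc}), we get $\lambda\le\delta(2\lambda+Ka)+\delta Ka$ and hence $\lambda\le4\delta Ka$. Now (\ref{split}) gives
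\begin{equation}\label{small}
\Phi(Y[0,k'))\le5\delta Ka/\gamma=\kappa a/4.
\end{equation}

For a bound in the other direction consider the walkers from $B(z,r)$ which hit $\hat S$ before leaving $B(z,r)$. Their mass is $a$. Discard those which start within distance $m$ of $\hat S$, those with guess $\si$, and those which hit $z+\overline V$ before leaving $B(z,r)$. By (\ref{td}), a mass of at least $a/2$ remains. The remaining walkers have guess $-\si$ and reach $\overline{Y[0,\zeta_0)}$ after time $m$ and before leaving $B(z,r)$. Hence, by (\ref{kappa}),
\[
\Phi(Y[0,\zeta_0))\ge\kappa a/2.
\]
Comparing this with (\ref{small}) shows that $k\le k'<\zeta_0$ on $\mathcal T^\si$.

By the strong Markov property of $Y$, each of the events
\[
\{k<\zeta_0,\ Y[k,\zeta]\cap S\ne\emptyset\}\qquad\mbox{and}\qquad\{k'<\zeta_0,\ Y_\zeta\in E\}
\]
has probability at most $\gamma$. If $\mathcal T^\si$ occurs and these two events do not, then $s=s_0$ and $Y_\zeta\notin E$. By (\ref{tb}) and (\ref{te}) this forces $Y_\zeta\in M^\si(\om^s)$, which proves (\ref{lead}).

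\medskip\noindent{\bf Step 3: There is no forbidden visit in earlier stages.}
Let $G^\si(\tilde\om)$ be the indicator of $G_j^\si$, evaluated for $X$ and $\xi$ in the environment $\tilde\om$. Put $\beta_t:=P_0[G^\si(\om)=0\mid\F_t]$.

Condition on $(\om,X,\xi)$ and fix a possible trajectory $\Gamma$ of $Y$ up to time $\zeta$. It determines the value $t$ of $s$. The quenched probability that $Y$ follows $\Gamma$ is a function of $\om^t|_\Gamma$, whereas $G^\si(\om^t)$ is a function of $\om^t|_{D_j}$. Since $\dist(\Gamma,V_t\cup D_j)>\rho$, these two restrictions are conditionally independent by (\ref{glue}). Also by (\ref{glue}), $G^\si(\om^t)=0$ has conditional probability $\beta_t$. We sum over $\Gamma$ and apply Doob's $L^2$-inequality to the martingale $(\beta_t\won\{\chi=\si\})_{t\ge m}$. With Lemma \ref{max} this gives
\begin{equation}\label{early}
\bP[\chi=\si,\ G^\si(\om^s)=0]=\bE[\beta_s\won\{\chi=\si\}]\le2\,P_0[\{\chi=\si\}\setminus G^\si_j]^{1/2}\le\gamma.
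\end{equation}
By (\ref{typ}), (\ref{lead}) and (\ref{early}), the events
\[
\mathcal E^\si:=\left\{Q\supseteq B(0,2br),\ G^\si(\om^s)=1,\ Y_\zeta\in M^\si(\om^s)\right\}
\]
satisfy $\bP[\mathcal E^+]+\bP[\mathcal E^-]\ge q-15\gamma$. Fix $\si$ such that
\begin{equation}\label{lower}
\bP[\mathcal E^\si]\ge q/4+\gamma.
\end{equation}

\medskip\noindent{\bf Step 4: Back to a single environment.}
Let $\varphi(\alpha):=\alpha(1+\log(1/\alpha))$, with $\varphi(0)=0$. This function increases on $[0,1]$. If a random variable with values in $[0,1]$ exceeds each level $v>0$ with probability at most $\alpha/v$, then its mean is at most $\varphi(\alpha)$.

For $|x|=br$ consider, as in \cite{OA26a}, the martingales $\pi_t(x):=P_0[X_T=x\mid\F_t]$ and the increasing process
\[
\Pi_t:=\sum_{|x|=br}\ \max_{i\le t}\pi_i(x).
\]
By Doob's maximal inequality,
\[
E_0[\Pi_T]\le\sum_{|x|=br}\varphi(P_0[X_T=x])\le1+d\log(2br+1).
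\]
Hence $P_0[\Pi_T>\Lambda]\le\gamma$ for $\Lambda:=(1+d\log(2br+1))/\gamma$. Note that $\Lambda=O(j)$.

For $t\ge0$, $|x|=br$ and an environment $\tilde\om$, run a walk from $x$ in $\tilde\om$ up to and including its exit from $B(x,2r)$. Consider the quenched probability that this walk ends in $M^\si(\tilde\om)$ and that $t$ is the first time at which $X$ is within distance $\rho$ of its range. Let $f_t(x,\tilde\om)$ be this probability multiplied by $G^\si(\tilde\om)\won\{Q\supseteq B(0,2br)\}$. It vanishes unless $|X_t|>r$, in which case $t>\tau_{j-1}$. Therefore $f_t(x,\tilde\om)$ is a function of $\xi,X_0,\ldots,X_t$ and $\tilde\om$.

On $\{s=t\}$ the environments $\om'$ and $\om^t$ agree along $Y[0,\zeta]$. Thus, writing $I_t:=\won\{t\le T,\ \Pi_t\le\Lambda\}$, which is $\F_t$-measurable, we get from (\ref{lower}) and (\ref{glue}) that
\begin{align}
\frac q4\le\bP[\mathcal E^\si,\Pi_T\le\Lambda]&\le\sum_{t,x}\bE\left[I_t\,\won\{X_T=x\}\,f_t(x,\om^t)\right]\nonumber\\
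&=\sum_{t,x}E_0\big[I_t\,\won\{X_T=x\}\,E_0[f_t(x,\om)\mid\F_t]\big]\nonumber\\
&=E_0\Big[\sum_x\sum_{t}I_t\,\pi_t(x)\,f_t(x,\om)\Big].\label{back}
\end{align}
The last expression involves only the original walker and its environment. Let
\[
v^*:=G^\si(\om)\max_{\tau_{j-1}\le t<\tau_j}h_Q\big(X_t,M^\si(\om)\big).
\]
For fixed $x$ the events in the definition of $f_t(x,\om)$, $t\le T$, are disjoint. Assume $Q\supseteq B(0,2br)$. On their union the walk from $x$ visits a site $y\in Q$ within distance $\rho$ of some $X_t$ with $\tau_{j-1}<t\le T<\tau_j$, and from there it reaches $M^\si(\om)$ without leaving $Q$. By (\ref{kappa}), $h_Q(y,M^\si(\om))\le h_Q(X_t,M^\si(\om))/\kappa$. So the strong Markov property, applied at the first visit to such a site, gives
\[
\sum_{t\le T}f_t(x,\om)\le v^*/\kappa.
\]
Moreover, $\sum_x\max_tI_t\pi_t(x)\le\Lambda$ by the definition of $I_t$. Hence (\ref{back}) yields $q/4\le\Lambda E_0[v^*]/\kappa$.

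Finally, let $v>0$ and stop $X$ at the first time in stage $j$ at which $h_Q(X_t,M^\si(\om))>v$. From there it visits $M^\si(\om)$ during stage $j$ with quenched probability at least $v$. Thus $\alpha_j^\si\ge vP_0[v^*>v]$, and consequently $E_0[v^*]\le\varphi(\alpha_j^\si)$. We have shown that
\[
\varphi(\alpha_j^\si)\ge\frac{\kappa q}{4\Lambda}\ge\frac{c'}j
\]
with $c'>0$ independent of $j$. For large $j$ this implies $\alpha_j^\si\ge c'/(2j\log j)$. This proves the proposition and completes the proof of Theorem \ref{main}.
\end{proof}

\section{Some consequences}
Call a random variable with values in $[-\infty,\infty]$ invariant if all its sublevel sets are invariant. By Theorem \ref{main} such a variable is $P_0$-a.s.\ constant. Hence it equals the same constant $P_{x,\om}$-a.s., for all $x$ and $\PP$-almost all $\om$.

\begin{corollary}
Let $d\ge1$ and assume {\rm(I)} or {\rm(II)}.
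\begin{itemize}
\item[(a)] $P_0[A_\ell]\in\{0,1\}$ for all $\ell\in\R^d\setminus\{0\}$.
\item[(b)] Every bounded measurable $u:\Om\to\R$ with $u(\om)=\sum_e\om(0,e)u(\theta^e\om)$ $\PP$-a.s.\ is $\PP$-a.s.\ constant.
\item[(c)] Let $c_n\in\R^d$ and $0<s_n\to\infty$ be deterministic. Then the set of accumulation points of $(X_n-c_n)/s_n$ is a.s.\ equal to a deterministic set. The upper and lower limits of $|X_n-c_n|/s_n$ and of $\log(1+|X_n|)/\log n$ are a.s.\ constant.
\item[(d)] For every measurable $B\subseteq\Om$, the probability that $\theta^{X_n}\om\in B$ infinitely often is $0$ or $1$. The set of weak accumulation points of the empirical measures $n^{-1}\sum_{i<n}\delta_{\theta^{X_i}\om}$ is a.s.\ equal to a deterministic set.
\item[(e)] If $\PP$ is uniformly elliptic, then for every $C\subseteq\Z^d$ the probability that $X_n\in C$ infinitely often is $0$ or $1$.
\end{itemize}
\end{corollary}
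\begin{proof}
(a) The event $A_\ell$ is invariant.

(b) The variable $\limsup_nu(\theta^{X_n}\om)$ is invariant and hence a.s.\ constant. It is the limit of a bounded quenched martingale with initial value $u(\om)$, so $u$ a.s.\ equals this constant.

(c) Translations and the time shift change each $X_n$ by a bounded amount. So the upper and lower limits in question are invariant, and so is $\liminf_n|(X_n-c_n)/s_n-y|$ for each $y\in\R^d$. The latter is a continuous function of $y$, or identically infinite, and its zeros are the accumulation points. It is determined by its values at rational $y$, which are a.s.\ constant.

(d) The first event is invariant. The second claim follows as in (c), using a metric on the compact space of probability measures on $\Om$.

(e) The event $\{\liminf_n\dist(X_n,C)<\infty\}$ is invariant. By uniform ellipticity and the conditional Borel--Cantelli lemma it coincides a.s.\ with the event that $C$ is visited infinitely often.
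\end{proof}

By (\ref{conv}), statement (b) is in fact equivalent to the conclusion of Theorem \ref{main}. Ellipticity cannot simply be omitted from the theorem. Indeed, let $d\ge2$ and let each site independently point to one uniformly chosen neighbor, to which the walker has to move. Then the walker ends up in a cycle, whose length is a non-constant invariant random variable.\vspace*{2mm}

{\bf Open problems:} (1) Under (I) or (II), are a.s.\ \emph{all} bounded harmonic functions of $\om$ constant, and not only the stationary ones? (2) Which mixing conditions can replace finite range of dependence in Theorem \ref{main}? Our proof needs exact independence in order to glue the two environments.

\end{document}
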